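\documentclass[12pt]{amsart}

\usepackage{amssymb,amsthm}

\newcommand{\A}{{\mathcal A}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\Or}{{\mathcal O}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\D}{\partial}
\newcommand{\area}{\operatorname{area}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dvol}{\operatorname{dvol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\II}{\operatorname{II}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{assumption}[equation]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

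\begin{document}

\begin{abstract}
Computations of R\'enyi entropies in three-dimensional gravity assume that,
among all hyperbolic $3$-manifolds bounded by a replica surface, the one of
least renormalized volume is replica symmetric and is a handlebody. We prove
that for any closed Riemann surface of genus at least two, the least volume
is attained by a filling to which every separating reflection extends. If the
regions between the mirrors have genus at most one, as they do for any number
of intervals in the vacuum state, then every filling of least volume is a
symmetric handlebody. The proof is a reduction to closed orbifolds, for which
Ricci flow gives a sharp lower bound on volume.
\end{abstract}

\title[Replica symmetry of hyperbolic fillings]
{Replica Symmetry of Least-Volume Hyperbolic Fillings via Ricci Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

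\section{Introduction}

\subsection{Fillings and replica symmetry}
Let $X$ be a closed Riemann surface whose components have genus at least two.
A {\em filling} of $X$ is an oriented convex cocompact hyperbolic
$3$-manifold $M$, with no closed components, whose conformal boundary is
identified with $X$. There are infinitely many fillings, of many topological
types. Each has a finite {\em renormalized volume} $V(M)$. We put
\[
\V(X) = \inf \{ V(M) : M \text{ is a filling of } X \}
\]
and call $M$ a {\em minimizer} if $V(M) = \V(X)$.

In three-dimensional gravity with negative cosmological constant, the action
of $M$ is a positive multiple of $V(M)$ plus a term that depends only on the
boundary \cite{Krasnov}. Thus the minimizers are the dominant saddle points
of the partition function of $X$. A basic question is whether they inherit
the symmetries of $X$.

The question is most important for replica surfaces. Let $Y$ be a compact
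connected Riemann surface with nonempty analytic boundary. Divide $\D Y$ into
two nonempty parts $A$ and $A'$, each a finite union of arcs and circles. For
$n \ge 1$, take surfaces $Y_j$, $j \in \Z/2n\Z$, that are alternately copies
of $Y$ and of its conjugate. Glue $Y_j$ to $Y_{j+1}$ along $A$ when $j$ is
even and along $A'$ when $j$ is odd. The result is the {\em replica surface}
$X_n$, whose partition function gives the $n$-th R\'enyi entropy of $A$ in
the state prepared by $Y$. The maps $Y_j \rightarrow Y_{j+2}$ generate the
{\em replica symmetry} $\Z/n\Z$. The vacuum state corresponds to a disk $Y$.

Following Headrick \cite{Headrick}, Faulkner \cite{Faulkner} and Hartman
\cite{Hartman} computed these entropies for several intervals in the vacuum.
The gravitational computation rests on two assumptions about the dominant
filling of $X_n$: that it is replica symmetric, and that it is a handlebody.
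The first assumption is also the starting point of the Lewkowycz-Maldacena
derivation of the Ryu-Takayanagi formula \cite{LM}. In this paper we prove
both, the first for all $Y$ and the second when $Y$ has genus at most one.

A {\em separating reflection} of a connected Riemann surface $X$ is an
anticonformal involution $\sigma$ whose fixed set $\gamma_\sigma$ disconnects
$X$. A {\em chamber} is a component of $X - \bigcup_\sigma \gamma_\sigma$,
where $\sigma$ runs over all separating reflections. A filling is
{\em symmetric} if every separating reflection extends to an isometry of it.

\begin{theorem} \label{main}
Let $X$ be a closed connected Riemann surface of genus at least two.
\begin{enumerate}
\item $X$ has a minimizer, and only finitely many up to isomorphism.
\item At least one minimizer is symmetric.
\item If every chamber has genus at most one then every minimizer is a
symmetric handlebody.
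\end{enumerate}
\end{theorem}

\begin{corollary} \label{replica}
Suppose that the replica surface $X_n$ has genus at least two. Then
$\V(X_n)$ is attained by a replica symmetric filling. If $Y$ has genus at
most one then every filling that attains $\V(X_n)$ is a replica symmetric
handlebody.
\end{corollary}

To our knowledge this was open even for two intervals in the vacuum.
Fillings other than handlebodies were studied by Yin \cite{Yin}.
Maxfield-Ross-Way \cite{MRW} compared actions numerically in families of
genus two surfaces and found that handlebodies dominate there.
Cremaschi-Giovannini-Schlenker \cite{CGS} gave conditions on $X$ for the
existence of a handlebody filling with $V < 0$. Bridgeman-Brock-Bromberg
\cite{BBB} and Vargas Pallete \cite{VP} found the infimum of $V$ when a
manifold with incompressible boundary is fixed and the conformal structure
varies. In our problem the conformal structure is fixed and the manifold
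varies.

\subsection{Discussion of the proof}
Our main tool is the lower volume bound for closed $3$-orbifolds that
Kleiner-Lott obtain from Ricci flow with surgery in \cite[Section 10]{KL},
extending work of Perelman \cite{Perelman}. They use the bound as a
variational principle. They choose a decomposition with the least hyperbolic
volume, and exclude a compressible cusp by constructing a metric with the
same lower scalar curvature bound and smaller volume. We apply this scheme
three times, to show that a minimizer has no cusps, that certain minimal
surfaces in it are totally geodesic, and that certain incompressible surfaces
cannot occur in it.

Fillings have infinite volume, so the bound does not apply to them directly.
Ricci flow on asymptotically hyperbolic manifolds has been used for related
purposes in \cite{BMW,DKM}. We avoid it by closing up a filling with a fine
circle packing, as in Brooks \cite{Brooks}. This produces a reflection
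orbifold that contains an almost isometric copy of any given compact part of
the filling. The volume of the added part cancels in the comparison.

The next step is the following inequality. For a hyperbolic surface $Y$ with
geodesic boundary, $DY$ denotes its double.

\begin{theorem} \label{reflection}
Suppose that a union $\gamma$ of disjoint simple closed geodesics divides $X$
into nonempty surfaces $Y_+$ and $Y_-$, with $\D Y_\pm = \gamma$. Then every
filling $M$ of $X$ satisfies
\[
V(M) \: \ge \: \tfrac12 \left( \V(DY_+) + \V(DY_-) \right).
\]
If equality holds then $M$ contains a totally geodesic surface, asymptotic to
$\gamma$, that separates $Y_+$ from $Y_-$.
\end{theorem}

This is the leading-order form of reflection positivity for the gravitational
path integral. Cut-and-paste arguments for inequalities of this type were
proposed by Colafranceschi-Marolf-Wang \cite{CMW}. The obstacle is that the
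Einstein-Hilbert action is not bounded below on the pasted configurations. We
cut along a least-area surface and double the two sides, which is the method
of Agol-Storm-Thurston \cite{AST} for manifolds of finite volume.

Theorem \ref{reflection} does not yet give symmetry, since the two sides of
the totally geodesic surface could be different manifolds with the same
volume. We break such ties using the length spectrum. This idea is due to
Calegari-Freedman-Walker \cite{CFW}, whose positivity theorem for closed
$3$-manifolds is the closest earlier result to Theorem \ref{main}(2).
Finally, if a symmetric minimizer as in Theorem \ref{main}(3) is not a
handlebody then we find a closed minimal surface that crosses a mirror.
Cutting along both surfaces creates convex corners, and rounding the corners
lowers the volume.

\subsection{Organization of the paper}
Section \ref{sec2} contains preliminaries on renormalized volume. In Section
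\ref{sec3} we prove the volume comparison and the existence of minimizers.
Section \ref{sec4} gives the proof of Theorem \ref{reflection}. In Section
\ref{sec5} we find a symmetric minimizer. Section \ref{sec6} treats
handlebodies and completes the proofs of Theorem \ref{main} and Corollary
\ref{replica}.

Hyperbolic metrics have curvature $-1$. The scalar curvature is $R$, and
$R_- = \max(-R,0)$. The mean curvature $H$ of a boundary is the trace of its
second fundamental form, with the sign for which a Euclidean ball has $H>0$.
We refer to \cite{Kapovich,Marden} for standard facts about Kleinian groups.

\section{Fillings and renormalized volume} \label{sec2}

In this section we describe the end of a filling and prove a compactness
result. We then extend the renormalized volume to metrics that are not
hyperbolic. The surface $X$ may be disconnected, and $h$ denotes its
hyperbolic metric.

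\subsection{Collars}

A {\em cusped filling} of $X$ is defined in the same way as a filling, except
that its components are only required to be geometrically finite without
rank-one cusps. Thus it may have rank-two cusps. Two cusped fillings are
{\em isomorphic} if they are related by an isometry that induces the identity
on $X$.

Let ${\mathcal Q}(X)$ be the finite-dimensional space of traceless,
self-adjoint, divergence-free endomorphisms $B$ of $TX$. The tensors
$h(B \cdot, \cdot)$ are the real parts of the holomorphic quadratic
differentials. For $B \in {\mathcal Q}(X)$ and large $t$, put
\begin{equation} \label{gB}
g_B = dt^2 + h(T_B \cdot, T_B \cdot), \qquad
T_B = \cosh t \cdot I + e^{-t} B.
\end{equation}
This metric is hyperbolic, and its volume form is
\begin{equation} \label{volform}
\left( \cosh^2 t + e^{-2t} \det B \right) dt \: \dvol_h.
\end{equation}
In particular, $g_0 = dt^2 + \cosh^2 t \cdot h$ is the metric of a Fuchsian
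end.

Epstein's construction \cite{Epstein,KS} parametrizes a neighborhood of the
conformal boundary of a cusped filling $M$ by $X \times [t_0, \infty)$, so
that the metric is $g_B$. Here $B = B(M)$ is a multiple of the real part of
the Schwarzian derivative of the developing map. We call this neighborhood
the {\em collar}. The coordinates $(\xi, 2e^{-t})$ extend smoothly to the
conformal boundary. Put $M_t = M - (X \times (t, \infty))$ and
$a(t) = \int_0^t \cosh^2 s \: ds$. The renormalized volume is
\begin{equation} \label{renvol}
V(M) = \lim_{t \rightarrow \infty} \left( \vol(M_t) - \area(X) \, a(t) \right).
\end{equation}
Other conventions, including the use of another conformal metric on $X$,
change $V$ by a constant that is the same for all fillings of $X$ \cite{KS}.

\begin{lemma} \label{collar}
One can choose $t_0$, and an upper bound for $|B(M)|$, depending only on $X$.
\end{lemma}
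\begin{proof}
Let $r$ be one tenth of the injectivity radius of $X$. For $\xi \in X$, the
ball of radius $5r$ around $\xi$ lifts to the domain of discontinuity, with
disjoint translates. So the developing map is univalent on this ball. By
Koebe's theorem such maps form a compact family, modulo M\"obius
transformations. This bounds $B(M)$. It also shows that the $r$-ball around
$\xi$ contains a round disk $D_\xi$ which contains a ball of definite radius
around $\xi$. Let $H_\xi$ be the half-space spanned by $D_\xi$.

The Epstein map is given by a universal formula in the developing map. Hence
for some $t_0 = t_0(X)$, it embeds the product of the $4r$-ball with
$[t_0, \infty)$ in $H^3$, and sends $\{\xi\} \times [t_0, \infty)$ into
$H_\xi$. Suppose that $(\xi,t)$ and $(\xi',t')$ have the same image in $M$.
Then suitable lifts of $H_\xi$ and $H_{\xi'}$ meet, and so do the
corresponding disks. Thus $\xi$ and $\xi'$ lie in the same lifted $4r$-ball,
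and $(\xi,t) = (\xi',t')$.
\end{proof}

\subsection{Compactness}

\begin{lemma} \label{compactness}
The function $V$ is bounded below on the cusped fillings of $X$. Let $M^k$ be
cusped fillings with $\sup_k V(M^k) < \infty$. Then after passing to a
subsequence, there is a cusped filling $M^\infty$ with
$V(M^\infty) \le \liminf_k V(M^k)$ and with the following property. If
$M^\infty$ has no cusps then $M^k$ is isomorphic to $M^\infty$ for large $k$.
\end{lemma}
\begin{proof}
Fix $t > t_0$. By (\ref{volform}), the difference $V(M) - \vol(M_t)$ is a
continuous function of $B(M)$, so it is bounded by Lemma \ref{collar}. This
gives the lower bound for $V$, and an upper bound for $\vol(M^k_t)$.

Pass to a subsequence so that $B(M^k) \rightarrow B$. Choose a basepoint in
each component of the collar. The injectivity radii at these points are
bounded below, so we can take pointed geometric limits. We identify the
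limits whose basepoints stay a bounded distance apart. The result $M^\infty$
is a complete hyperbolic manifold containing a collar with metric $g_B$, and
$\vol(M^\infty_t) \le \liminf_k \vol(M^k_t)$. For large $t'$, the manifold
$M^\infty_{t'}$ has finite volume and compact convex boundary. So $M^\infty$
is a cusped filling, and $V(M^\infty) \le \liminf_k V(M^k)$.

Suppose that $M^\infty_t$ is compact. For large $k$ it embeds almost
isometrically in $M^k$, and we can arrange that the embedding is the identity
in collar coordinates near the boundary. Its image is then all of $M^k_t$.
Extending by the identity on the collar gives a biLipschitz diffeomorphism
$M^\infty \rightarrow M^k$ that induces the identity on $X$. On each
component, a lift to $H^3$ has an equivariant quasiconformal boundary map
that is conformal on the domain of discontinuity. The limit set has measure
zero, by Ahlfors' theorem for geometrically finite groups. So the boundary
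map is a M\"obius transformation, which gives the isomorphism.
\end{proof}

\subsection{The action}

For a region $U$ in a Riemannian $3$-manifold or $3$-orbifold, put
\[
\A(U,g) = \int_U \left( R_-/6 \right)^{\frac32} \dvol_g.
\]
This is the volume of $U$ if $g$ is hyperbolic.

\begin{definition}
Let $W$ be a compact oriented $3$-manifold with boundary $X$. A smooth metric
$g$ on its interior is {\em admissible} if it equals some $g_B$ on a collar
$X \times [t_1, \infty)$ of the boundary. Its {\em action} is
\[
\A(g) = \lim_{t \rightarrow \infty} \left( \A(W_t, g) - \area(X) \, a(t) \right),
\]
where $W_t$ is the complement of $X \times (t, \infty)$ in the interior of
$W$.
\end{definition}

From now on, an estimate on a tensor in the collar is taken with respect to
$g_0$, and holds for any fixed number of covariant derivatives. Fix a smooth
function $\chi : \R \rightarrow [0,1]$ that equals $1$ on $(-\infty, 0]$ and
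$0$ on $[1, \infty)$. Put $\chi_T(t) = \chi(t-T)$.

\begin{lemma} \label{change}
Given $B, B' \in {\mathcal Q}(X)$, define a metric $g$ by (\ref{gB}), using
$\widehat{B} = \chi_T B + (1 - \chi_T) B'$ in place of $B$. Then, uniformly
in $T$,
\[
R_g = -6 + O(e^{-4t}), \qquad
\dvol_g = \left( 1 + O(e^{-4t}) \right) \dvol_{g_0}.
\]
Hence the tensor $B$ of an admissible metric can be changed to $B'$ with an
arbitrarily small change in the action.
\end{lemma}
\begin{proof}
We have $g = g_0 + k + O(e^{-4t})$, where
$k = 2 e^{-t} \cosh t \cdot h(\widehat{B} \cdot, \cdot) = O(e^{-2t})$. The
tensor $k$ is traceless, vanishes on $\D_t$ and is divergence-free on each
slice. So it is divergence-free for the warped product $g_0$. Since $g_0$ is
Einstein, the linearized scalar curvature
\begin{equation} \label{linear}
- \Delta \tr k + \dv \dv k - \langle \Ric, k \rangle
\end{equation}
vanishes. The remaining terms are $O(e^{-4t})$. The estimate for the volume
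form follows from (\ref{volform}). As $\dvol_{g_0}$ grows like $e^{2t}$, the
action changes by $O(e^{-2T})$.
\end{proof}

\begin{lemma} \label{crease}
Let $g$ be obtained by gluing smooth metrics along an isometry of their
boundaries $\Sigma$. Suppose that $g$ is smooth outside a compact set, and
that the two mean curvatures of $\Sigma$ have nonnegative sum. Then $g$ can
be changed on a compact set to a smooth metric, with an arbitrarily small
increase of $\A$.
\end{lemma}
\begin{proof}
Miao \cite[Proposition 3.1]{Miao} mollifies $g$ in the normal direction, in a
$\delta$-neighborhood of $\Sigma$. The resulting metrics converge uniformly
to $g$ as $\delta \rightarrow 0$, and their scalar curvatures are bounded
below independently of $\delta$. The construction is local along $\Sigma$.
Where $g$ is already smooth the mollified metrics stay bounded in $C^2$, so
we can cut off the modification there. The modified region has volume tending
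to zero, and the integrand of $\A$ is bounded on it.
\end{proof}

\section{Volume comparison} \label{sec3}

In this section we show that the action of an admissible metric is at least
$\V(X)$, and that $\V(X)$ is attained.

\subsection{Closed orbifolds}

Let $\Or$ be a closed orientable $3$-orbifold with no bad $2$-dimensional
suborbifolds. Let $V_{hyp}(\Or)$ be the total volume of the hyperbolic pieces
in its geometric decomposition. We recall that $\Or$ is obtained from an
irreducible orbifold $\Or'$ by $0$-surgeries, i.e.\ connected sums and
self-sums. Suppose that $\Or'$ is cut along disjoint incompressible Euclidean
$2$-suborbifolds. Then any resulting component with a finite-volume
hyperbolic structure is one of the hyperbolic pieces \cite[Chapter 3]{BMP}.

The next result is the input from Ricci flow. It is the computation of the
invariant $\sigma(\Or)$ in \cite[Section 10]{KL}, together with the
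incompressibility of cusps proved there, rescaled to curvature $-1$.

\begin{proposition}[\cite{Perelman,KL}] \label{KLbound}
If $\Or$ is connected and $V_{hyp}(\Or) > 0$ then every Riemannian metric on
$\Or$ satisfies
\[
R_{\min} \cdot \vol(\Or)^{\frac23} \: \le \: -6 \, V_{hyp}(\Or)^{\frac23}.
\]
\end{proposition}

The following integral form is a standard consequence.

\begin{lemma} \label{integral}
Every metric $g$ on $\Or$ satisfies $\A(\Or,g) \ge V_{hyp}(\Or)$.
\end{lemma}
\begin{proof}
We can assume that $\Or$ is connected and $V_{hyp}(\Or) > 0$. By Proposition
\ref{KLbound}, no metric has $R \ge 0$. So the conformal Laplacian of $g$ has
a negative eigenvalue, and the method of sub- and supersolutions gives
$g = w^4 \widetilde{g}$ with $R_{\widetilde{g}} = -6$. The volume
$\widetilde{V}$ of $\widetilde{g}$ is at least $V_{hyp}(\Or)$. We have
$R_g w^5 = -8 \widetilde{\Delta} w - 6w$. Dividing by $w$, integrating and
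using H\"older's inequality gives
\[
6 \widetilde{V} \: \le \: \int (R_g)_- \, w^4 \dvol_{\widetilde{g}} \: \le \:
\left( \int (R_g)_-^{\frac32} \dvol_g \right)^{\frac23}
\widetilde{V}^{\frac13}.
\]
Thus $\widetilde{V} \le \A(\Or,g)$.
\end{proof}

\subsection{Closing up a filling}

We use the theorem of Brooks \cite{Brooks} in the following form; see also
\cite[Section 2]{FPS}. A cusped filling $M$ has quasiconformal deformations
$M^k$, with dilatation tending to one, whose conformal boundaries carry
packings by round disks with triangular interstices. The diameters of the
disks and interstices can be taken to tend to zero. Since the dilatation
tends to one, there are diffeomorphisms $\phi_k : M \rightarrow M^k$ whose
biLipschitz constants tend to one, and for which the pullback metrics
converge smoothly on compact sets \cite[Appendix B]{McMullen}.

Each interstice lies in a {\em dual disk}, whose boundary passes through its
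three vertices. Let $Q^k$ be obtained from $M^k$ by removing the open
half-spaces spanned by all of the disks and dual disks. It has finite volume
and totally geodesic faces. Each edge joins a face of one kind to a face of
the other kind, at a right angle. Each point of tangency gives an ideal
vertex with a rectangular link. For fixed $t$ and large $k$, the interior of
$Q^k$ contains $\phi_k(M_t)$.

The double $\Or^k$ of $Q^k$ along all of its faces is an orientable
hyperbolic orbifold of finite volume. It has two torus cusps for each cusp of
$M$, and one cusp with cross-section $S^2(2,2,2,2)$ for each point of
tangency. Doubling instead along one kind of face and then along the other
gives a manifold that double covers $\Or^k$.

\begin{proposition} \label{comparison}
For every compact oriented $3$-manifold $W$ with boundary $X$, there is a
cusped filling $M$ of $X$ such that $\A(g) \ge V(M)$ for all admissible
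metrics $g$ on $W$.
\end{proposition}
\begin{proof}
By the prime decomposition, $W$ is obtained by $0$-surgeries from a manifold
$W'$ with irreducible components and boundary $X$. Cut $W'$ along a maximal
family of disjoint, pairwise nonparallel incompressible tori. Let $W^0$ be
the union of the pieces that meet $X$. Each of them is irreducible and
atoroidal, and has a boundary component of genus at least two. By Thurston's
hyperbolization theorem, $W^0$ has a geometrically finite hyperbolic
structure with a cusp at each torus and no other parabolics. By the
Ahlfors-Bers theory we can deform it so that its conformal boundary is $X$.
This is $M$.

By Lemma \ref{change}, we can assume that $g$ agrees with the metric of $M$
on $X \times [t_1, \infty)$. It is then enough to show that for $t > t_1 + 1$,
\begin{equation} \label{compactversion}
\A(W_t, g) \ge \vol(M_t).
\end{equation}
Let $g_k$ be obtained from $g$ by interpolating, on $X \times [t-1,t]$, to
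the pullback under $\phi_k$ of the metric of $M^k$. Then
$g_k \rightarrow g$ smoothly on $W_t$. Remove the two copies of $\phi_k(M_t)$
from $\Or^k$ and insert two copies of $(W_t, g_k)$. The ends of the resulting
Riemannian orbifold are the hyperbolic cusps with cross-section
$S^2(2,2,2,2)$.

Truncate these cusps and double, to obtain a closed orbifold
$\widehat{\Or}$. To make the metric smooth, we change the warping function
$e^{-s}$ of each cusp on an interval of length one, so that it is constant
near the cut. The curvature there is bounded independently of the depth of
the cut. Hence the resulting change in $\A$ can be made less than $1/k$.

The orbifold $\widehat{\Or}$ is double covered by a manifold, so it has no
bad suborbifolds. It is obtained by $0$-surgeries from an irreducible
orbifold that splits, along incompressible Euclidean suborbifolds, into two
copies of $\Or^k$ and copies of the pieces of $W' - W^0$. So
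$V_{hyp}(\widehat{\Or}) \ge 2 \vol(\Or^k)$. Lemma \ref{integral} gives
\[
2 \left( \vol(\Or^k) - 2 \vol(\phi_k(M_t)) + 2 \A(W_t, g_k) \right)
+ \frac1k \: \ge \: 2 \vol(\Or^k).
\]
The terms $\vol(\Or^k)$ cancel. Letting $k \rightarrow \infty$ proves
(\ref{compactversion}).
\end{proof}

\subsection{Existence of minimizers}

\begin{proposition} \label{existence}
The surface $X$ has a minimizer, and only finitely many up to isomorphism.
Every admissible metric $g$, on any compact oriented $3$-manifold with
boundary $X$, satisfies $\A(g) \ge \V(X)$.
\end{proposition}
\begin{proof}
Cusped fillings exist, by Proposition \ref{comparison} applied to a union of
handlebodies. Let $v$ be the infimum of $V$ over all of them. By Lemma
\ref{compactness}, it is finite and is attained. By Proposition
\ref{comparison}, every admissible metric has $\A(g) \ge v$.

We claim that a cusped filling $M$ with $V(M) = v$ has no cusps. The argument
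is a version of Anderson's construction \cite{Anderson}, which is also used
in \cite[Section 10]{KL}. Cut off a cusp along a horospherical torus
$\Sigma$. The removed part has volume $\frac12 \area(\Sigma)$, and the
remaining part has $H = -2$ along $\Sigma$. Choose a simple closed geodesic
on the flat torus $\Sigma$, and write its length as $2 \pi \sinh \rho$. There
is a smooth hyperbolic tube of radius $\rho$ whose boundary is isometric to
$\Sigma$, with this geodesic as meridian. The tube has
\[
H = \coth \rho + \tanh \rho > 2, \qquad
\vol = \tfrac12 \area(\Sigma) \tanh \rho < \tfrac12 \area(\Sigma).
\]
Replace every cusp by such a tube and apply Lemma \ref{crease}. If $M$ has a
cusp then we obtain an admissible metric with $\A < v$, which is a
contradiction.

Thus $v = \V(X)$ and minimizers exist. Given any sequence of minimizers, the
limit in Lemma \ref{compactness} has $V = v$ and hence has no cusps. So
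infinitely many members of the sequence are isomorphic. This proves
finiteness.
\end{proof}

\section{Doubling along a minimal surface} \label{sec4}

In this section we prove Theorem \ref{reflection}.

\begin{assumption}
In this section $X$, $\gamma$ and $Y_\pm$ are as in Theorem
\ref{reflection}, and $M$ is a filling of $X$ with $B(M) = B$.
\end{assumption}

Put $Z = \gamma \times [t_0, \infty)$. This surface is totally geodesic for
$g_0$. Near $\gamma$, let $s$ be arclength along $\gamma$ and let $y$ be the
signed distance from $\gamma$, positive on $Y_+$. Put $z = y \cosh t$. For
large $t$, the set $U = \{|z| < 1\}$ is a tubular neighborhood of $Z$, and
$\D_z$ is the unit normal of $Z$ for $g_0$. The part of $U$ with
$T \le t \le T+1$ has volume $O(e^T)$.

\subsection{Walls}

The next lemma is a weak form of the known boundary regularity of minimal
surfaces in hyperbolic space; see \cite{AM} and references therein. We
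include a proof.

\begin{lemma} \label{wall}
There is a properly embedded minimal surface $S$ that divides $M$ into
manifolds $P_+$ and $P_-$, with common boundary $S$ and with no compact
components, such that the following holds. For large $t$, the surface $S$ is
a graph $z = f(s,t)$ with $f = O(e^{-3t/2})$, and $P_\pm$ agrees with
$Y_\pm \times [t, \infty)$ outside of $U$.
\end{lemma}
\begin{proof}
Let $E_T$ minimize the perimeter in $M_{T+1}$, among the sets that agree with
$Y_+ \times (T, \infty)$ outside of $M_T$. As $T \rightarrow \infty$, a
subsequence converges to a locally perimeter-minimizing set $E$. Its boundary
$S$ is a smooth embedded minimal surface. (See \cite{Maggi} for the theory
used here.) Let $P_+$ and $P_-$ be the closures of $E$ and of its complement.
Removing a compact component from either would lower the perimeter, so there
are no such components.

Let $D$ be a small round disk whose closure lies in the interior of $Y_+$,
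and let $H_D \subset M$ be the half-space that it spans. For large $T$, the
set $H_D - E_T$ is relatively compact. The distance $d$ from $\D H_D$
satisfies $\Delta d = 2 \tanh d > 0$ in $H_D$. By the divergence theorem, if
$H_D - E_T$ had positive volume then adding it to $E_T$ would lower the
perimeter. Thus $H_D \subset P_+$. The same holds for $Y_-$ and $P_-$.

Each point of $\gamma$ has tangent round disks of a definite size on both
sides. In upper half-space coordinates, the corresponding hemispheres deviate
from $Z$ by $O(r^2)$ at Euclidean height $r$, which is $O(r)$ in the
hyperbolic metric. So for any $\delta > 0$ and for sufficiently large $t$,
the set $P_\pm$ agrees with $Y_\pm \times [t, \infty)$ outside of the
$\delta$-neighborhood of $Z$. By De Giorgi's regularity theorem for flat
minimizers, $S$ is a graph $z = f(s,t)$ for large $t$, where $f$ and its
derivatives tend to zero as $t \rightarrow \infty$.

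Since $g_B - g_0 = O(e^{-2t})$, the mean curvature of $Z$ in $M$ is
$O(e^{-2t})$. Subtracting it from the minimal surface equation for $f$ gives
$Lf = O(e^{-2t})$. Here $L$ is a linear elliptic operator whose coefficients
approach those of the Jacobi operator $\Delta_Z - 2$ of $g_0$. We have
\[
(\Delta_Z - 2) \, e^{-3t/2} =
\left( \tfrac94 - \tfrac32 \tanh t - 2 \right) e^{-3t/2}.
\]
So for large $t$, we have $L e^{-3t/2} \le - e^{-3t/2}$ and the zeroth-order
coefficient of $L$ is negative. As $f \rightarrow 0$ at infinity, the maximum
principle gives $|f| \le C e^{-3t/2}$. The bounds on derivatives follow from
the Schauder estimates.
\end{proof}

We call $S$ a {\em wall} for $\gamma$. The region between $S$ and $Z$ has
finite volume. Hence the limits
\[
V(P_\pm) = \lim_{t \rightarrow \infty}
\left( \vol(P_\pm \cap M_t) -  \area(Y_\pm) \, a(t) \right)
\]
exist, and $V(M) = V(P_+) + V(P_-)$.

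\subsection{Doubles}

A {\em modification} of $P_+$ is an oriented Riemannian $3$-manifold $P$,
with smooth boundary, that agrees with $P_+$ outside of compact sets. We
define $\A(P)$ in the same way as $V(P_+)$, with the volume replaced by $\A$.

\begin{lemma} \label{double}
If $P$ is a modification of $P_+$ with $H \ge 0$ on $\D P$ then
$2 \A(P) \ge \V(DY_+)$. The same holds for $P_-$ and $Y_-$.
\end{lemma}
\begin{proof}
We first straighten the end. Let $\psi$ be a cutoff function with support in
$(-1,1)$ that equals one near zero. For large $t_1$, the map
$\Psi(s,z,t) = (s, z + \psi(z) f(s,t), t)$ extends by the identity to a
diffeomorphism from $Y_+ \times [t_1, \infty)$ to the end of $P$. The tensor
$k = \Psi^* g_B - g_B$ is supported in $U$ and is $O(e^{-3t/2})$. For large
$T$, replace the metric $g_B + k$ on the end by
\[
g' = g_{\chi_T B} + \chi_T k.
\]
This is the original metric for $t \le T$, and is $g_0$ for $t \ge T+1$. For
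$T \le t \le T+1$, Lemma \ref{change} shows that the scalar curvature and the
volume density of $g'$ differ from those of $g_0$ by $O(e^{-4T})$ outside of
$U$, and by $O(e^{-3T/2})$ in $U$. So $\A(P)$ changes by $O(e^{-T/2})$.

For $g'$, the mean curvature $H$ of the boundary is $O(e^{-3T/2})$ when
$T \le t \le T+1$, and vanishes on the rest of the end. Let $d$ be the
distance from the boundary. Extend $H$ to be constant along normal geodesics.
Put $w = 1 + \frac14 d \, \psi(d) H$ on the end and $w = 1$ elsewhere. With
$\nu$ the outward normal, the mean curvature for $w^4 g'$ is
$w^{-3} (4 \D_\nu w + Hw)$, which vanishes on the end. The function $w - 1$
is $O(e^{-3T/2})$ and its support has volume $O(e^T)$. So $\A(P)$ again
changes by $O(e^{-T/2})$.

Now double $(P, w^4 g')$ along its boundary. Outside of a compact set, the
double is $DY_+ \times [T+2, \infty)$ with the smooth metric $g_0$. By Lemma
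\ref{crease}, it can be smoothed to an admissible metric with an arbitrarily
small increase of the action. Proposition \ref{existence} gives
$2 \A(P) + O(e^{-T/2}) \ge \V(DY_+)$. Let $T \rightarrow \infty$.
\end{proof}

\subsection{The reflection inequality}

Theorem \ref{reflection} is contained in the following proposition.

\begin{proposition} \label{equality}
We have $2 V(P_\pm) \ge \V(DY_\pm)$. If equality holds for both signs then
\begin{enumerate}
\item $S$ is totally geodesic, and coincides with $Z$ for large $t$.
\item Near $\gamma$, the tensor $B$ is invariant under reflection in
$\gamma$.
\item The double $DP_\pm$ is a minimizer for $DY_\pm$, and $B(DP_\pm)$ is the
double of the restriction of $B$ to $Y_\pm$.
\end{enumerate}
\end{proposition}
\begin{proof}
The inequality is Lemma \ref{double} with $P = P_\pm$. Suppose that equality
holds and that the second fundamental form $\II$ of $S$ is nonzero at some
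point. Near this point, write the metric of $P_+$ as $du^2 + h_u$, where $u$
is the distance from $S$. Let $K$ be a compactly supported field of traceless
self-adjoint endomorphisms of the level surfaces of $u$. As $S$ is minimal,
we can choose $K$ so that $\int_S \langle K, \II \rangle \neq 0$. Put
\[
g_\epsilon = du^2 + h_u(e^{\epsilon K} \cdot, \cdot).
\]
The volume form does not depend on $\epsilon$, so $S$ remains minimal. The
derivative $k$ of $g_\epsilon$ at $\epsilon = 0$ is traceless and vanishes on
$\D_u$. By (\ref{linear}), the derivative of $R$ is $\dv \dv k$. Hence
\[
\frac{d}{d\epsilon} \Big|_{\epsilon = 0} \A(P_+, g_\epsilon)
= - \frac14 \int_{P_+} \dv \dv k
= - \frac14 \int_S (\dv k)(\nu)
= \frac14 \int_S \langle K, \II \rangle \neq 0.
\]
For small $\epsilon$ of the appropriate sign, this contradicts Lemma
\ref{double}. So $S$ is totally geodesic.

For $\xi \in \gamma$, the curve $t \rightarrow (\xi,t)$ is a geodesic at
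distance $O(e^{-3t/2})$ from $S$. Along a geodesic in $H^3$, the hyperbolic
sine of the signed distance from a plane is a linear combination of $e^t$ and
$e^{-t}$. So the geodesic lies in $S$. This proves (1).

The shape operator of a level surface of $t$ is $e^t T_B^{-1} - I$. Since $Z$
is totally geodesic and tangent to $\D_t$, this operator preserves the
tangent line of $\gamma$. Then so does $B$. That is, the corresponding
quadratic differential is real along $\gamma$, and (2) follows from Schwarz
reflection.

By (1) and (2), the double $DP_\pm$ is a hyperbolic manifold with no closed
components. Outside of a compact set it is a collar whose tensor is the
double of $B|_{Y_\pm}$. So it is a filling of $DY_\pm$, with
$V(DP_\pm) = 2 V(P_\pm) = \V(DY_\pm)$.
\end{proof}

\section{Symmetric minimizers} \label{sec5}

In this section we show that a minimizer with extremal length spectrum is
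symmetric.

\begin{assumption}
Hereafter $X$ is connected.
\end{assumption}

\subsection{Length spectra}

For a convex cocompact hyperbolic $3$-manifold $M$ and for $L > 0$, put
\[
N_M(L) = \sum_c \frac{1}{m(c)}.
\]
Here $c$ runs over the oriented closed geodesics of length $L$, primitive or
not, around which parallel transport is the identity, and $m(c)$ is the
multiplicity of $c$. In any bounded range of lengths there are finitely many
closed geodesics. For sums of such functions, we write $N \prec N'$ if
$N(L) < N'(L)$ at the smallest $L$ where they differ. This is a total order
that is compatible with addition.

The next lemma is a version, for fillings, of the comparison of spectra in
\cite{CFW}.

\begin{lemma} \label{spectrum}
Let $M$ be a filling of $X$. Let $S$ be a nonempty totally geodesic wall that
coincides with $Z$ for large $t$. Then either the identity map of $S$ extends
to an isometry $P_+ \rightarrow P_-$, or
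\[
2 N_M \: \prec \: N_{DP_+} + N_{DP_-}.
\]
\end{lemma}
\begin{proof}
An {\em arc} of $P_\pm$ is an oriented geodesic segment that meets $S$
exactly at its endpoints $x$ and $y$. Identify the tangent space of $P_\pm$
at $x$ with $T_x S \oplus \R$ using the inward normal, and the one at $y$
with $T_y S \oplus \R$ using the outward normal. The {\em type} of the arc
consists of its length, its initial vector and its parallel transport map
$T_x S \oplus \R \rightarrow T_y S \oplus \R$. Let ${\mathcal T}_\pm$ be the
set of types of arcs of $P_\pm$. A type is {\em matched} if it lies in
${\mathcal T}_+ \cap {\mathcal T}_-$.

Arcs of bounded length lie in a compact set. Indeed, far out in the collar, a
ball of fixed radius centered on $S$ is isometric to a ball in $H^3$ and
meets $S$ in a single plane, so it contains no arc.

\smallskip
\noindent
{\em Step 1.}
Let $S_0$ be a component of $S$, and identify its universal cover with a
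plane $\Pi \subset H^3$. Develop the universal covers of the components of
$P_+$ and $P_-$ that contain $S_0$, both on the same side of $\Pi$. This
gives convex sets $C_+$ and $C_-$, each an intersection of half-spaces. Each
boundary plane is {\em marked} by a locally isometric map to $S$. The arcs
that start on $S_0$ correspond to the segments from $\Pi$ to the other
boundary planes. The type of an arc determines the segment, the plane at its
endpoint and the marking of this plane. By convexity, every segment from
$\Pi$ to another boundary plane gives an arc. Hence an arc is matched if and
only if its final plane is a boundary plane of both $C_+$ and $C_-$, with the
same marking.

Suppose that all types are matched. Then $C_+ = C_-$, with the same markings.
The deck group of $C_\pm$ is the group of its isometries that preserve the
markings, since such an isometry agrees with a deck transformation to first
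order at a boundary point. So the two deck groups are equal. Every component
of $P_\pm$ meets $S$, as $M$ is connected. Thus the identity map of $S$
extends to an isometry $P_+ \rightarrow P_-$.

Suppose from now on that some type is unmatched. Let $\ell$ be the infimum of
the lengths of unmatched arcs. A minimizing sequence stays in a compact set,
and the boundary planes are locally finite. So after lifting, a subsequence
joins a fixed pair of disjoint planes. Hence $\ell$ is positive and is
attained. An unmatched arc of length $\ell$ realizes the distance between its
two planes, so it is orthogonal to $S$ at both ends.

\smallskip
\noindent
{\em Step 2.}
For $i,j \in \{+,-\}$, let $M_{ij}$ be the result of gluing a copy of $P_i$
to a copy of $P_j$ along $S$. Put
\[
\Theta = N_{M_{++}} + N_{M_{--}} - N_{M_{+-}} - N_{M_{-+}}
= N_{DP_+} + N_{DP_-} - 2N_M.
\]
The contributions to $\Theta$ of the closed geodesics that lie in $S$, or are
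disjoint from $S$, cancel. Every other closed geodesic is a concatenation of
an even number of arcs.

Let ${\mathcal W}_k(L)$ be the set of sequences
$\tau = (\tau_1, \ldots, \tau_{2k})$ in ${\mathcal T}_+ \cup {\mathcal T}_-$
with the following properties: the final vector of each entry is the initial
vector of the next one, cyclically; the total length is $L$; and the
composition of the parallel transport maps is the identity. Put
$o_i(\tau) = 1$ if all odd-numbered entries lie in ${\mathcal T}_i$, and
$o_i(\tau) = 0$ otherwise. Define $e_j(\tau)$ similarly, using the
even-numbered entries.

A sequence with $o_i e_j = 1$ describes a closed geodesic $c$ in $M_{ij}$,
starting with an arc in the first copy. If $c$ consists of $2k$ arcs then it
is described by $k/m(c)$ such sequences. Therefore
\[
\Theta(L) = \sum_{k \ge 1} \frac1k \sum_{\tau \in {\mathcal W}_k(L)}
\big( o_+(\tau) - o_-(\tau) \big) \big( e_+(\tau) - e_-(\tau) \big).
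\]
A summand vanishes unless $\tau$ has both an unmatched odd-numbered entry and
an unmatched even-numbered entry. So $\Theta(L) = 0$ for $L < 2\ell$.

If $L = 2\ell$ then a nonzero summand comes from a pair $(\tau_1, \tau_2)$ of
unmatched types of length $\ell$, which are orthogonal to $S$. As the total
parallel transport is the identity, $\tau_2$ is the reverse of $\tau_1$. Then
$\tau_1$ and $\tau_2$ lie in the same set ${\mathcal T}_\pm$, and the summand
is $+1$. There is at least one such pair. Thus $\Theta(2\ell) > 0$.
\end{proof}

\subsection{Construction of a symmetric minimizer}

\begin{proposition} \label{symmetric}
For each minimizer of $X$, there is a symmetric minimizer $M$ with the same
tensor $B$. Each separating reflection $\sigma$ extends to the reflection of
$M$ in a wall for $\gamma_\sigma$.
\end{proposition}
\begin{proof}
Among the finitely many minimizers with the given tensor $B$, choose $M$ so
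that $N_M$ is maximal with respect to $\prec$.

Let $\sigma$ be a separating reflection. It is an isometry of $h$, and the
geodesics $\gamma_\sigma$ divide $X$ into connected halves $Y_\pm$ that are
exchanged by $\sigma$. We use $\sigma$ to identify both $DY_+$ and $DY_-$
with $X$. Let $S$ be a wall for $\gamma_\sigma$. Since
$V(P_+) + V(P_-) = \V(X)$, equality holds for both signs in Proposition
\ref{equality}. By part (2) of that proposition and analytic continuation,
$\sigma^* B = B$ on $X$. By part (3), $DP_+$ and $DP_-$ are minimizers of $X$
with tensor $B$.

By the choice of $M$, we have $N_{DP_+} + N_{DP_-} \preceq 2 N_M$. Lemma
\ref{spectrum} now gives an isometry $P_+ \rightarrow P_-$ that is the
identity on $S$. Together with its inverse, it defines a reflection of $M$ in
$S$. The induced map on $X$ is anticonformal and fixes $\gamma_\sigma$
pointwise, so it is $\sigma$.
\end{proof}

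\section{Handlebodies and proof of Theorem \ref{main}} \label{sec6}

In this section we complete the proof of Theorem \ref{main}. We first show
that a closed minimal surface in a minimizer cannot cross a wall
transversely.

\begin{lemma} \label{round}
Let $P'$ be a Riemannian $3$-manifold with corners. Suppose that its faces
are minimal, and that the corner locus is a finite union of circles, along
each of which two distinct faces meet at an angle less than $\pi$. Then one
can remove a neighborhood of the corner locus so that the remainder has
smooth boundary with $H \ge 0$.
\end{lemma}
\begin{proof}
Near a corner circle, choose coordinates $(\theta,x,y)$ in which $P'$ is
$S^1 \times \{x \ge 0, y \ge 0\}$. Choose a smooth convex curve $\kappa$ in
the quadrant that agrees with the axes outside a compact arc, and has
positive curvature on the interior of this arc. We arrange that near one
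endpoint the arc is the graph of $q(x) = e^{-1/(1-x)}$, $x \le 1$, and that
it has the same form near the other endpoint. Note that $|q| + |q'| \le q''$
near $x = 1$. For small $\delta > 0$, round the corner along
$S^1 \times \delta \kappa$.

Away from the endpoints of the arc, the mean curvature is at least
$c/\delta - C$, where $c, C > 0$ do not depend on $\delta$. Near an endpoint,
the surface is the graph of $F(x) = \delta q(x/\delta)$. Its mean curvature
has the form $\alpha F'' + \beta$, with $\alpha \ge c$. Since the face
$\{y = 0\}$ is minimal, $|\beta| \le C (|F| + |F'|)$. So the mean curvature
is at least $(c/\delta - C) \, q''$. For small $\delta$, both lower bounds
are nonnegative.
\end{proof}

\begin{lemma} \label{nocross}
Let $M$ be a minimizer of $X$ and let $S$ be a wall for a separating
reflection. Then any closed embedded minimal surface $\Sigma \subset M$ that
is transverse to $S$ is disjoint from $S$.
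\end{lemma}
\begin{proof}
As in the proof of Proposition \ref{symmetric}, we have $2 V(P_+) = \V(X)$.
Split $P_+$ open along $\Sigma \cap P_+$. The result has minimal faces, and
has corners of angle less than $\pi$ along the preimage of $\Sigma \cap S$.
If $\Sigma \cap S \neq \emptyset$ then Lemma \ref{round} gives a hyperbolic
modification $P$ of $P_+$ with $H \ge 0$ and $\A(P) < V(P_+)$. This
contradicts Lemma \ref{double}.
\end{proof}

\begin{proposition} \label{handlebody}
Suppose that every chamber of $X$ has genus at most one. Then a minimizer $M$
as in Proposition \ref{symmetric} is a handlebody.
\end{proposition}
\begin{proof}
The separating reflections generate a finite group $G$, which acts on
$M \cup X$. By the equivariant loop theorem \cite{MY}, there is a
$G$-invariant family of disjoint properly embedded disks whose boundaries
normally generate the kernel of $\pi_1(X) \rightarrow \pi_1(M)$. Straighten
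the essential boundary curves. This gives a $G$-invariant union $c$ of
disjoint simple closed geodesics, possibly empty, that bound disjoint disks
and normally generate the kernel.

If all components of $X - c$ are planar then $M$ is a handlebody, since it is
irreducible. Suppose that some component $X_0$ is not planar. Capping it off
with disks gives a closed embedded two-sided surface $F \subset M$. As $c$
normally generates the kernel, $F$ is incompressible. Its genus is at least
two, because $\pi_1(M)$ does not contain $\Z^2$. Hence $X_0$ does not lie in
a chamber, and so it meets $\gamma_\sigma$ for some separating reflection
$\sigma$. Then $\sigma(X_0) = X_0$. Let $S$ be the wall fixed by $\sigma$.

Write $M = H^3/\Gamma$. Lift a point of $X_0 \cap \gamma_\sigma$ to the
domain of discontinuity. Let $\Pi$ be the plane over $S$ whose boundary
contains the lift, and let $\widetilde{\sigma}$ be the reflection in $\Pi$.
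It preserves the component of the preimage of $X_0$ that contains the lift.
So it normalizes the stabilizer $\Gamma_0 \cong \pi_1(F)$ of this component.
The induced automorphism of $\Gamma_0$ comes from an orientation-reversing
homeomorphism of $F$, so it is not the identity. If the limit set $\Lambda$
of $\Gamma_0$ were contained in $\D \Pi$ then $\widetilde{\sigma}$ would fix
$\Lambda$ pointwise, and hence would commute with $\Gamma_0$. Thus $\Lambda$,
which is invariant under $\widetilde{\sigma}$, has points on both sides of
$\D \Pi$.

For large $t$, the compact manifold $M_t$ has convex boundary. So there is a
least-area map in the homotopy class of $F$ \cite{SY}. By
\cite[Theorem 5.1 and Section 7]{FHS}, its image is an embedded connected
minimal surface $\Sigma$, possibly one-sided. A lift of $\Sigma$ accumulates
on all of $\Lambda$. Therefore $\Sigma$ meets $S$ and is not contained in
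$S$.

The surface $\sigma(\Sigma)$ is also the image of a least-area map homotopic
to $F$. By \cite[Theorem 6.2]{FHS}, it is either equal to $\Sigma$ or
disjoint from $\Sigma$. Both surfaces contain $\Sigma \cap S$, so they are
equal. An embedded $\sigma$-invariant surface that is tangent to $S$ at a
point must coincide with $S$ near that point. By unique continuation, this
would imply $\Sigma \subset S$. Thus $\Sigma$ is transverse to $S$, which
contradicts Lemma \ref{nocross}.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{main}.}
Part (1) is in Proposition \ref{existence}, and part (2) follows from
Proposition \ref{symmetric}. For part (3), let $M'$ be any minimizer. By
Propositions \ref{symmetric} and \ref{handlebody}, there is a symmetric
handlebody filling $M$ with $B(M) = B(M')$. The two collars are isometric, so
they have the same holonomy representation of $\pi_1(X)$. As
$\pi_1(X) \rightarrow \pi_1(M)$ is onto, $M$ is the cover of $M'$ that
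corresponds to the image of $\pi_1(X)$. The preimage of the conformal
boundary of $M'$ lies in the conformal boundary of $M$, which is connected
and maps with degree one. So the covering has degree one, and $M'$ is
isomorphic to $M$. \qed

\medskip
\noindent
{\bf Proof of Corollary \ref{replica}.}
The surface $X_n$ is connected. For each odd $r$, the natural maps
$Y_j \rightarrow Y_{r-j}$ are compatible with the gluings and define a
separating reflection of $X_n$. The reflection for $r = -1$ followed by the
one for $r = 1$ is the generator $Y_j \rightarrow Y_{j+2}$ of the replica
symmetry. So a symmetric filling is replica symmetric. The fixed sets of
these reflections cover the boundaries of the $Y_j$'s. Hence each chamber
lies in a copy of $Y$, and its genus is at most that of $Y$. Now apply
Theorem \ref{main}. \qed

\begin{remark}
If some chamber has genus at least two then we do not claim that every
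minimizer is symmetric, or that some minimizer is a handlebody. An
incompressible surface may then lie within a single chamber, where Lemma
\ref{nocross} does not apply. Also, our results concern smooth hyperbolic
fillings and integer $n$. They do not address matter fields or the analytic
continuation in $n$ that is used in \cite{LM}.
\end{remark}

\end{document}
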